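\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\bf R}}
\def\CC{{\bf C}}
\def\HH{{\bf H}}
\def\ZZ{{\bf Z}}
\def\QQ{{\bf Q}}
\def\QF{{\cal QF}}
\def\pr{{\mathfrak p}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\newtheorem{thmI}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Boundary dimension for punctured torus groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the size of the boundary of the space $\QF$ of quasifuchsian once
punctured torus groups. We prove that there is a constant $d$, with $1<d<2$,
which is the Hausdorff dimension of the boundary of the Maskit slice and of
every Bers slice. The boundary of $\QF$ itself has dimension $2+d$. The constant
is the critical exponent of a series formed from the derivatives of the trace
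polynomials at the ends of the rational pleating rays of Keen and Series.

We also prove that the boundary of each of these slices is asymptotically
self-similar at the fixed points of pseudo-Anosov mapping classes. For the
punctured torus, this answers a question of McMullen.
\end{abstract}

\section{Introduction}

In \cite{KS1,KS2}, Keen and Series showed how to find the boundary of the
quasifuchsian space of the punctured torus by following {\em pleating rays}.
Along a rational ray, the trace of the curve which carries the bending is real
and is a non-singular coordinate, and the ray ends when this trace reaches $2$.
The boundary curves drawn in this way look like fractals. In this paper we prove
that the boundaries of the Bers and Maskit slices really are fractals, and that
they all have the same dimension.

\smallskip
A {\em punctured torus group} is a marked discrete free subgroup of $PSL(2,\CC)$
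on two generators whose commutator is parabolic. By Minsky's theorem
\cite{Minsky}, it is determined by two end invariants $\nu_\pm$ in the closed
upper half plane $\overline\HH$. Fixing $\nu_-\in\HH$ gives a {\em Bers slice},
and fixing $\nu_-=\infty$ gives the {\em Maskit slice}. Each slice has a standard
embedding as a domain in $\CC$. We write $F(\tau)$ for the point at which
$\nu_+=\tau$, so that $F$ maps $\HH$ conformally onto the slice and maps the real
axis to its boundary.

We prove

\begin{thmI}\label{thm:dim}
There is a constant $d$, $1<d<2$, such that every subarc of the boundary of the
Maskit slice, and every subarc of the boundary of any Bers slice, has Hausdorff
dimension $d$.
\end{thmI}

This is in contrast with the boundary of the Mandelbrot set, with which these
curves are often compared, and which has dimension $2$ \cite{Shishikura}.

The constant $d$ can be read off from the pleating rays. In the Maskit slice, the
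trace of the simple closed curve of slope $r\in\QQ$ is a polynomial $t_r(\mu)$ in
the parameter $\mu$. The ray of slope $r$ ends at the cusp $\mu_r=F(r)$, where
$t_r(\mu_r)=2$. If $w=a_1\ldots a_n$ is a word in the positive integers and $r$
is the continued fraction $[0;a_1,\ldots,a_n]$, set $D(w)=|t_r'(\mu_r)|$. The
sign $\asymp$ means that a ratio is bounded above and below by positive
constants.

\begin{thmI}\label{thm:series}
We have $D(ww')\asymp D(w)D(w')$ for all words $w,w'$, and $D(a)\asymp a^3$ for
words of one letter. The series
$$\sum_{r\in\QQ\cap[0,1]}|t_r'(\mu_r)|^{-s}$$
converges if and only if $s>d$.
\end{thmI}

The space $\QF$ has real dimension four, and we can also measure its whole
boundary.

\begin{thmI}\label{thm:QF}
The boundary of $\QF$ in the character variety has Hausdorff dimension $2+d$.
\end{thmI}

In \cite{McM}, McMullen asked whether the boundary of a Bers slice is
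self-similar. Computer evidence was given in \cite{KSWY}. Let $g\in PSL(2,\ZZ)$
be hyperbolic, with attracting and repelling fixed points $\nu$ and $\nu'$. The
action of $g$ on the character variety fixes the group with end invariants
$(\nu',\nu)$. Its derivative there has eigenvalues $m^{\pm1}$ with $|m|>1$.

\begin{thmI}\label{thm:selfsim}
For the Maskit slice and for any Bers slice, the curves
$$x\mapsto m^n\bigl(F(g^nx)-F(\nu)\bigr)$$
converge, uniformly on compact subsets of $\hat\RR-\{\nu'\}$, to an injective
curve $\Phi$ with $\Phi\circ g=\Phi/m$. Up to a complex scalar factor, $\Phi$
does not depend on the slice.
\end{thmI}

Minsky \cite{Minsky} proved that the boundaries in question are Jordan curves.
Miyachi \cite{Miyachi} proved that they have cusps at the rational points, where
he showed that the derivative of the trace is non-zero. Goodman \cite{Goodman}
found points about which they spiral. Wright \cite{Wright} computed the
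asymptotics of the cusps $\mu_{1/a}$. The hyperbolicity of the fixed point of a
single pseudo-Anosov class is due to McMullen \cite{McM} and Kapovich
\cite{Kapovich}; see also Cantat \cite{Cantat}. Very recently, $\QF$ has been
characterized by Bowditch's trace conditions \cite{BQ}; we do not use this. We
know of no earlier published bound on the dimension of these curves beyond the
trivial ones, $1$ and $2$. Our results concern only the punctured torus, and we do
not compute the numerical value of $d$.

\smallskip
In \cite{KS2}, a slice is studied through the trace of a
simple closed curve, regarded as a holomorphic coordinate near the place where
that curve is pinched. Keen and Series prove that such a coordinate is
non-singular by combining a local theorem with a limit theorem. At the cusps,
theorem~\ref{thm:series} gives non-singularity for all curves at once, with uniform constants.

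We obtain this from two results, the {\em local expansion theorem} and the
{\em distortion theorem}. The first concerns the variation of the traces along
the continued fraction expansion of a boundary point. It says that a certain
Hermitian form in this variation increases at a definite rate. The form increases
because the ideal tetrahedra of a punctured torus bundle are positively oriented
\cite{Lackenby,Gueritaud}. A limit argument makes the rate uniform, even when the
partial quotients are unbounded. The second result says that the total expansion
depends, up to a bounded factor, only on the partial quotients. From there on,
the boundary can be treated much like the limit set of a conformal iterated
function system.

Several of the tools are borrowed. The positivity of a Hermitian form attached to
positively oriented tetrahedra goes back to Neumann and Zagier \cite{NZ} and Choi
\cite{Choi}. The use of monotone forms to prove hyperbolicity is in the manner of
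Wojtkowski \cite{Woj}. The proof that $d>1$ follows Bowen's argument for
quasicircles \cite{Bowen}. In our setting it comes down to the fact that a
partial quotient $a$ shrinks the boundary by $a^{-3}$, but shrinks the real axis
only by $a^{-2}$.

\smallskip
Section~\ref{sec:background} collects the results which we quote.
Section~\ref{sec:chains} sets up the action of continued fractions on traces. The
local expansion and distortion theorems are proved in
sections~\ref{sec:expansion} and~\ref{sec:distortion}, and applied to slices in
section~\ref{sec:slices}. Theorems~\ref{thm:dim}, \ref{thm:series}
and~\ref{thm:QF} are proved in section~\ref{sec:dimension}.
Section~\ref{sec:selfsim} contains the proof of theorem~\ref{thm:selfsim} and two
examples. Two computational lemmas are proved in the appendix.

\section{Background}\label{sec:background}

Throughout, $C$, $c$ and $\theta$ denote positive constants, with $\theta<1$,
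whose values may change from line to line.

\subsection{Traces}

Simple closed curves on the punctured torus are indexed by their slopes
$r\in\hat\QQ$, the vertices of the Farey tessellation. A {\em Markov map} is a
function $\phi:\hat\QQ\to\CC$ whose values $x,y,z$ and $x,y,z'$ on any two
adjacent Farey triangles satisfy
\begin{equation}\label{eq:markov}
x^2+y^2+z^2=xyz,\qquad z+z'=xy,\qquad zz'=x^2+y^2 .
\end{equation}
Such a map is determined by its values on one triangle. The non-zero Markov maps
form a complex surface $V$.

The traces of a lift of a punctured torus group to $SL(2,\CC)$ form a Markov map,
which determines the group up to conjugacy \cite{Bowditch}. The four lifts differ
by changing two of the three signs on a triangle. The map has no zeros, because
the group has no elliptic elements. Set
$$p_j=\phi(1/j)/\phi(0),\qquad j=0,1,2,\ldots,$$
where $1/0=\infty$. Since $\phi(0)=(1+p_0^2+p_1^2)/p_0p_1$, the pair $(p_0,p_1)$
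is a coordinate system on $V$ near any such map.

\subsection{End invariants}

We identify Teichm\"uller space with $\HH$ in such a way that the curve of slope
$r$ is pinched at $r$. Let $\Delta$ be the diagonal of $\hat\RR\times\hat\RR$. We
use the following parts of \cite{Minsky}, theorems A, B and 4.1.

\begin{thm}[Minsky]\label{thm:minsky}
\begin{enumerate}
\item The end invariants $(\nu_-,\nu_+)$ give a bijection from the space of
punctured torus groups to $\overline\HH\times\overline\HH-\Delta$, whose inverse
is continuous. The space $\QF$ corresponds to $\HH\times\HH$ and is dense.
\item Suppose that $\nu_\pm$ are finite, that $\Im\nu_\pm\le1/2$, and that
$|\Re(\nu_+-\nu_-)|$ is large enough. Let $\lambda$ be the complex length of the
curve of slope $\infty$, with $\Re\lambda>0$ and $|\Im\lambda|\le\pi$. Then the
hyperbolic distance from $2\pi i/\lambda$ to $\nu_+-\overline{\nu_-}+i$ is bounded
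by a universal constant.
\end{enumerate}
\end{thm}

The inverse in part 1 has a unique continuous lift
$$Q:\overline\HH\times\overline\HH-\Delta\to V$$
which gives the Fuchsian groups $Q(\tau,\tau)$ positive traces. The map
$Q(\sigma,\tau)$ is holomorphic in $\tau\in\HH$ and antiholomorphic in
$\sigma\in\HH$. The group $PGL(2,\ZZ)$ acts on $\HH$ by isometries, and
\begin{equation}\label{eq:symm}
Q(\tau,\sigma)=\overline{Q(\sigma,\tau)},\qquad
Q(\sigma,\tau)\circ g=Q(g^{-1}\sigma,g^{-1}\tau).
\end{equation}
In the second formula, the left side must be replaced by its complex conjugate if
$g$ reverses orientation. Both formulas hold on the Fuchsian groups, and so hold
everywhere.

\subsection{Slices}\label{sec:slicedefs}

Each slice comes with a holomorphic immersion $\Psi:\CC\to V$ such that
$Q(\nu_-,\tau)=\Psi(F(\tau))$.

For the Maskit slice \cite{KS1}, the Markov map $\Psi(\mu)$ takes the values
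\begin{equation}\label{eq:maskit}
\phi(\infty)=2,\qquad \phi(n)=-i(\mu-2n),\quad n\in\ZZ .
\end{equation}
Here $\Im F>0$ and $F(\tau+1)=F(\tau)+2$, and $t_r(\mu)=\Psi(\mu)(r)$.

For the Bers slice based at $Y\in\HH$, the plane $\CC$ is the space of cusp forms
on the fixed surface. The point $F(\tau)$ is the Schwarzian derivative of the
corresponding component of the regular set, and $\Psi$ is the holonomy map. The
slice is bounded. As $Y$ varies, these planes form a holomorphic line bundle over
Teichm\"uller space. The holonomy map from the total space to $V$ is a local
biholomorphism \cite{Luo}.

In both cases $F$ is univalent on $\HH$. It is continuous and injective on
$\overline\HH$, with the point $\infty$ omitted in the Maskit case \cite{Minsky}.

\subsection{Tetrahedra}

Let $e=[r,r']$, $r<r'$, be an interval whose ends are joined by a Farey edge. We
call $e$ itself an {\em edge}, and set $z_e=(\phi(r')/\phi(r))^2$.

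\begin{prop}\label{prop:positive}
Let $\sigma\in[-\infty,-1]$, let $\nu\in e\subset[0,1]$, and let
$\phi=Q(\sigma,\nu)$. Then $\Im z_e\ge0$.
\end{prop}

\begin{proof}
Suppose that $\sigma$ and $\nu$ are the fixed points of a hyperbolic element of
$PSL(2,\ZZ)$. Then $\phi$ is the fibre group of a punctured torus bundle. The
monodromy triangulation of its infinite cyclic cover has one ideal tetrahedron
for each Farey edge separating $\sigma$ from $\nu$. The Ptolemy coordinate of the
ideal arc of slope $r$ is $\phi(r)$, so the tetrahedron belonging to $e$ has
shape $-1/z_e$; see \cite{ASWY}. By the theorem of Lackenby \cite{Lackenby} and
Gu\'eritaud \cite{Gueritaud}, all these tetrahedra are positively oriented. Such
pairs $(\sigma,\nu)$ are dense, and $Q$ is continuous.
\end{proof}

The orientation convention can be checked at $Q(\infty,1/2)$, where
$\phi(0)=\sqrt3-i$ and $\phi(1)=\sqrt3+i$.

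Call $e$ {\em flat} if $z_e$ is real. Flat edges do occur, but there cannot be too
many of them. Two nested edges are {\em consecutive} if they are sides of the
same Farey triangle.

\begin{lemma}\label{lem:flat}
Let $\sigma,\nu,\phi$ be as in proposition~\ref{prop:positive}. Let
$e_1\supset\cdots\supset e_8$ be consecutive edges in $[0,1]$ which contain
$\nu$. Then for some $k$, neither $e_k$ nor $e_{k+1}$ is flat.
\end{lemma}

The proof is in section~\ref{app:flat}.

\section{Chains}\label{sec:chains}

\subsection{Continued fractions}

For an integer $a\ge1$, let $g_a(\tau)=1/(a+\bar\tau)$. This is an orientation
reversing element of $PGL(2,\ZZ)$. For a word $w=a_1\ldots a_n$, possibly empty,
write $|w|=n$, let $w^*$ be the reversed word, and set
$$g_w=g_{a_1}\circ\cdots\circ g_{a_n},\qquad I_w=g_w([0,1]).$$
Distinct words give distinct maps. Each $g_a$ maps the rectangle
$$B=\{\tau: 0\le\Re\tau\le1,\ 0\le\Im\tau\le\epsilon\}$$
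into itself. For the moment $\epsilon=1/2$; it will be made smaller in
section~\ref{sec:expansion}. The usual formulas for convergents show that on $B$,
\begin{equation}\label{eq:gauss}
|g_w'|\asymp|I_w|\le C2^{-|w|},\qquad |I_{wa}|\asymp a^{-2}|I_w| .
\end{equation}

Define
$$P(\sigma,\tau)=Q(-1/\sigma,\tau),\qquad T_a\phi=\overline{\phi\circ g_a},\qquad
T_w=T_{a_n}\circ\cdots\circ T_{a_1}.$$
The map $P$ is continuous and injective on $B\times B$. Since
$g_a^{-1}(-1/\sigma)=-1/g_a(\sigma)$, equation~(\ref{eq:symm}) gives
\begin{equation}\label{eq:shift}
T_wP(\sigma,g_w\tau)=P(g_{w^*}\sigma,\tau).
\end{equation}
The {\em chain} of type $w$ with parameters $\sigma,\tau\in B$ is the sequence
$$\phi_j=P(g_{a_j}\cdots g_{a_1}\sigma,\ g_{a_{j+1}}\cdots g_{a_n}\tau),
\qquad 0\le j\le n .$$
Thus $\phi_j=T_{a_j}\phi_{j-1}$, and every segment of a chain is a chain. A chain
of length one is a {\em step}.

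\subsection{The Hermitian form}

Continuous branches of $\log p_0$ and $\log p_1$ embed the compact set
$P(B\times B)$ in $\CC^2$. We use these coordinates to form differences, norms and
determinants. A tangent vector is then $v=(\xi_0,\xi_1)$, where
$\xi_j=\dot p_j/p_j$. Set
$$h(v)=\Im(\bar\xi_0\xi_1),$$
so that $|h(v)|\le|v|^2/2$.

\begin{lemma}\label{lem:flux}
Let $\phi,T_a\phi$ be a step. The derivative $M$ of $T_a$ at $\phi$ is conjugate
linear, preserves $|\det(v,v')|$, and satisfies
\begin{equation}\label{eq:flux}
h(Mv)-h(v)=\sum_{j=1}^a\frac{2\Im(p_j^2)}{|1+p_j^2|^2}\,|\xi_j|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:markov}), $p_{j+1}p_{j-1}=1+p_j^2$. Hence
$$\xi_{j+1}+\xi_{j-1}=\frac{2p_j^2}{1+p_j^2}\,\xi_j .$$
The map $(\xi_{j-1},\xi_j)\mapsto(\xi_j,\xi_{j+1})$ has determinant one. Multiplying
the equation by $\bar\xi_j$ shows that
$\Im(\bar\xi_j\xi_{j+1})-\Im(\bar\xi_{j-1}\xi_j)$ is the $j$th term
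of~(\ref{eq:flux}). The coordinates of $T_a\phi$ are the conjugates of $1/p_a$ and
$p_{a+1}/p_a$. So $Mv$ is the conjugate of $(-\xi_a,\xi_{a+1}-\xi_a)$, and
$h(Mv)=\Im(\bar\xi_a\xi_{a+1})$.
\end{proof}

The terms in (\ref{eq:flux}) belong to the edges $[0,1/j]$, $1\le j\le a$. Along a
chain, they belong to the successive edges containing $I_w$, starting from
$[0,1]$. If the parameters are real, every term is non-negative by
proposition~\ref{prop:positive}.

\subsection{Large partial quotients}

As $a\to\infty$, the two points of a step approach $P(\sigma,0)$ and $P(0,\tau)$.
Let $E^-(\sigma)$ be the tangent line at $P(\sigma,0)$ to the curve $\phi(0)=2$.
Let $E^+(\tau)$ be the tangent line at $P(0,\tau)$ to the curve $\phi(\infty)=2$.

\begin{lemma}\label{lem:parabolic}
The form $h$ is negative definite on $E^-(\sigma)$ and positive definite on
$E^+(\tau)$.
\end{lemma}

\begin{proof}
At $P(0,\tau)$ put $x=\phi(0)$. By (\ref{eq:maskit}), $\Re x>0$, $p_0=2/x$ and
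$p_1=(x+2i)/x$. On $E^+$ this gives
$$h=2|\dot x|^2\Re x\,/\,|x(x+2i)|^2 .$$
At $P(\sigma,0)$ put $y=\phi(\infty)$. By (\ref{eq:symm}) and (\ref{eq:maskit}),
$\Re y>0$, $\phi(0)=2$ and $\phi(1)=y+2i$. On $E^-$ this gives
$h=-2|\dot y|^2\Re y/|y(y+2i)|^2$.
\end{proof}

The derivatives of the maps $T_a$ are unbounded, but their graphs behave well.

\begin{lemma}\label{lem:fans}
Let $\phi,\phi'$ be a step of type $a$ with parameters $\sigma,\tau$ and
derivative $M$. The following hold, with constants independent of the step.
\begin{enumerate}
\item $\|M\|\le Ca^3$. If $h(v)\ge0$, then $|Mv|\ge ca^3|v|$.
\item Let $\tilde\phi,\tilde\phi'$ be another step of type $a$, with derivative
$\tilde M$, and let $\kappa=|\tilde\phi-\phi|+|\tilde\phi'-\phi'|$. Then
$\|\tilde M-M\|\le Ca^3\kappa$, and $(\tilde\phi-\phi,\tilde\phi'-\phi')$ lies within
$C\kappa^2$ of the graph of $M$.
\item If $a\to\infty$ and the parameters converge to $\sigma,\tau$, then the graph
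of $M$ converges to $E^-(\sigma)\times E^+(\tau)$.
\end{enumerate}
\end{lemma}

The proof is in section~\ref{app:fans}.

\section{The local expansion theorem}\label{sec:expansion}

Given a chain, let $M_j$ be the derivative of $T_{a_j}$ at $\phi_{j-1}$. A sequence
of vectors $v_0,\ldots,v_n$ is an {\em $\eta$-solution} if each pair
$(v_{j-1},v_j)$ lies within $\eta(|v_{j-1}|+|v_j|)$ of the graph of $M_j$. It is a
{\em solution} if $v_j=M_jv_{j-1}$.

By lemma~\ref{lem:parabolic} and compactness, we can fix $c_0\in(0,1/2)$ so that
the cone
$${\cal C}=\{v: h(v)\ge c_0|v|^2\}$$
contains $E^+(\tau)$ for all $\tau\in B$. This cone has non-empty interior.

\begin{thm}[Local expansion theorem]\label{thm:expansion}
There are $\epsilon,\eta,c>0$ such that every $\eta$-solution, along any chain of
any length $n$, satisfies
\begin{equation}\label{eq:expansion}
c\sum_{j=0}^n|v_j|^2\le h(v_n)-h(v_0)+c_0|v_0|^2 .
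\end{equation}
\end{thm}

\begin{proof}
It is enough to prove (\ref{eq:expansion}) for $n<8$, and to prove it without the
term $c_0|v_0|^2$ for $n=8$. A general chain can then be cut into an initial
segment of length less than $8$ followed by blocks of length $8$, and the
inequalities added.

Suppose that for some $n\le8$ the assertion fails along a sequence with
$\epsilon,\eta,c\to0$. Normalize so that $\sum|v_j|^2=1$. Pass to a subsequence along
which the vectors and the parameters of each step converge, and along which each
letter is either constant or tends to $\infty$. The limiting parameters are real.

Consider the limiting vectors. If the $j$th letter is finite, then
$v_j=M_jv_{j-1}$, and $h(v_j)\ge h(v_{j-1})$ by (\ref{eq:flux}) and
proposition~\ref{prop:positive}. If it is infinite, then $v_{j-1}\in E^-$ and
$v_j\in E^+$ by lemma~\ref{lem:fans}. In that case $h(v_j)>h(v_{j-1})$ unless both
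vectors vanish, by lemma~\ref{lem:parabolic}.

On the other hand, the failure of the assertion gives $h(v_n)\le h(v_0)$ in the
limit. So $h(v_j)$ is constant in $j$, and the two vectors at any infinite letter
vanish. If $n<8$ we also obtain $v_0=0$. The maps $M_j$ at finite letters are
invertible. Hence all the $v_j$ vanish if $n<8$ or if some letter is infinite,
which contradicts the normalization.

There remains the case of eight finite letters. Every term of every sum
(\ref{eq:flux}) is then zero. These terms belong to at least eight consecutive
edges. By lemma~\ref{lem:flat}, there are two consecutive edges $e,e'$ among them
which are not flat for $\phi_0$. The derivatives of $\log z_e$ and $\log z_{e'}$ in
the direction $v_0$ must therefore vanish. But these two functions are local
coordinates on $V$, being twice the logarithms of two independent ratios of the
traces on one triangle. So $v_0=0$, and again all the $v_j$ vanish.
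\end{proof}

From now on $\epsilon$, and with it $B$, is fixed as in the theorem. Call a
solution {\em expanding} if it is a segment of a non-zero solution which starts in
${\cal C}$.

If $v_0\in{\cal C}$, then (\ref{eq:expansion}) shows that $h(v_j)\ge0$ for every
$j$. It also shows that the sums $S_j=\sum_{i\le j}|v_i|^2$ satisfy
$S_j\le C(S_j-S_{j-1})$, so that $S_{j-1}\le\theta^2S_j$. Together with
lemma~\ref{lem:fans}, this proves that every expanding solution satisfies
\begin{equation}\label{eq:growth}
h(v_j)\ge0,\qquad |v_j|\asymp a_j^3|v_{j-1}|,\qquad
|v_i|\le C\theta^{j-i}|v_j|\quad(i\le j).
\end{equation}

\section{The distortion theorem}\label{sec:distortion}

We first show that two chains of the same type are exponentially close away from
their ends.

\begin{lemma}\label{lem:close}
If $\phi_j$ and $\tilde\phi_j$ are chains of the same type and of length $n$, then
$|\tilde\phi_j-\phi_j|\le C\theta^{\min(j,n-j)}$.
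\end{lemma}

\begin{proof}
Let $\delta_j=\tilde\phi_j-\phi_j$; these vectors are bounded. By
(\ref{eq:gauss}), the arguments of $P$ in $\phi_j$ and $\tilde\phi_j$ differ by at
most $C2^{-\min(j,n-j)}$. By the uniform continuity of $P$ and part 2 of
lemma~\ref{lem:fans}, there is therefore an $N$, independent of the chains, such
that $\delta_N,\ldots,\delta_{n-N}$ is an $\eta$-solution.

For $N\le k<n/2$ put $U_k=\sum_{j=k}^{n-k}|\delta_j|^2$.
Theorem~\ref{thm:expansion} gives
$$U_k\le C(|\delta_k|^2+|\delta_{n-k}|^2)=C(U_k-U_{k+1}).$$
So $U_N$ is bounded and $U_{k+1}\le\theta^2U_k$. The result follows.
\end{proof}

\begin{thm}[Distortion theorem]\label{thm:distortion}
There are numbers $R(w)>0$, with $R=1$ for the empty word, such that along every
chain of type $w$ and for every expanding solution,
$$|v_n|/|v_0|\asymp\|M_n\cdots M_1\|\asymp1/R(w).$$
Moreover,
\begin{equation}\label{eq:R}
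R(ww')\asymp R(w)R(w'),\qquad R(a)\asymp a^{-3},\qquad R(w)\le C\theta^{|w|}.
\end{equation}
\end{thm}

\begin{proof}
Let $v_j$ and $\tilde v_j$ be expanding solutions along two chains of type $w$. By
lemmas~\ref{lem:fans} and~\ref{lem:close},
$\|\tilde M_j-M_j\|\le Ca_j^3\kappa_j$ with $\sum\kappa_j\le C$. Since $M_j$
preserves $|\det|$, (\ref{eq:growth}) gives
\begin{align*}
|\det(v_j,\tilde v_j)|
&\le|\det(v_{j-1},\tilde v_{j-1})|+|v_j|\,|(\tilde M_j-M_j)\tilde v_{j-1}|\\
&\le|\det(v_{j-1},\tilde v_{j-1})|+C\kappa_j|v_j||\tilde v_j| .
\end{align*}
Let $\alpha_j=|\det(v_j,\tilde v_j)|/|v_j||\tilde v_j|$, the sine of the angle between
the two complex lines. Summing, and using (\ref{eq:growth}) again, we find
$$\alpha_j\le C\Bigl(\theta^{2j}+\sum_{i\le j}\theta^{2(j-i)}\kappa_i\Bigr).$$
Hence $\sum\alpha_j\le C$.

We can choose unit vectors in the lines of $v_{j-1}$ and $\tilde v_{j-1}$ which
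differ by at most $2\alpha_{j-1}$. So the ratios $|v_j|/|v_{j-1}|$ and
$|\tilde v_j|/|\tilde v_{j-1}|$ differ by at most $Ca_j^3(\alpha_{j-1}+\kappa_j)$.
Both ratios are comparable to $a_j^3$. Their logarithms therefore differ by at most
$C(\alpha_{j-1}+\kappa_j)$. Summing over $j$ gives
$|v_n|/|v_0|\asymp|\tilde v_n|/|\tilde v_0|$.

Define $R(w)=|v_0|/|v_n|$ for one choice of chain and expanding solution. The
statement about the operator norm holds because ${\cal C}$ contains a basis. The
first estimate in (\ref{eq:R}) holds because segments of expanding solutions are
expanding. The other two come from (\ref{eq:growth}).
\end{proof}

\section{Slices}\label{sec:slices}

\subsection{Standard position}

Call a slice {\em standard} if $\nu_-=-1/\sigma$, where either $\sigma=0$ or $\sigma$
is in the interior of $B$. The first case is the Maskit slice. For a standard slice
we have $\Psi(F(\tau))=P(\sigma,\tau)$.

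\begin{lemma}\label{lem:standard}
Let $\nu$ be irrational and let $Y\in\overline\HH$, $Y\ne\nu$. There are arbitrarily
short intervals $g([0,1])$ containing $\nu$, with $g\in PSL(2,\ZZ)$, such that
$g^{-1}Y=-1/\sigma$ with $\sigma\in B$. If $Y\in\HH$, we may take $\sigma$ in the
interior of $B$.
\end{lemma}

\begin{proof}
After an integer translation, $\nu=[0;a_1,a_2,\ldots]$. Define $\sigma_n$ by
$g_{a_1\ldots a_n}(-1/\sigma_n)=Y$, so that $\sigma_{n+1}=g_{a_{n+1}}\sigma_n$. The
images under $g_{a_1\ldots a_n}$ of the region $\Re\tau\ge0$ shrink to $\nu$.
So $\Re\sigma_n>0$ for large $n$. From the next index on we have
$0<\Re\sigma_n<1$, and $\Im\sigma_n\to0$. Take $n$ large and even.
\end{proof}

A change of marking by $g\in PSL(2,\ZZ)$ carries one Bers slice to another by a
linear map. Thus, apart from countably many points, the boundary of any Bers slice
is a countable union of linear images of arcs $F([0,1])$ of standard slices. These
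arcs can be taken arbitrarily small. For the Maskit slice, the boundary is the
union of the translates of $F([0,1])$.

\subsection{The size of a boundary arc}

Fix a standard slice. The constants in this section depend on $\sigma$, but are
uniform for $\sigma$ in a compact subset of the interior of $B$.

\begin{prop}\label{prop:tangent}
Let $\tau\in B$, let $w$ be a word of length $n$, and let $v_j$ be the solution along
the chain of type $w$ with parameters $\sigma,\tau$ for which
$v_0=\Psi'(F(g_w\tau))$. Then $|v_n|\asymp1/R(w)$.
\end{prop}

\begin{proof}
Since $F(B)$ is compact, $|v_0|\asymp1$. The upper bound follows from
theorem~\ref{thm:distortion}. For the Maskit slice $v_0\in E^+\subset{\cal C}$, so the
lower bound also follows.

Now let $\sigma$ be in the interior of $B$. By continuity we may assume that
$\Im\tau>0$. Differentiating the chain with respect to $\Re\sigma$ gives another
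solution $u_j$. Each $\phi_j$ is a uniformly bounded holomorphic or
antiholomorphic function of $\sigma$ on the interior of $B$. So Cauchy's estimate
gives $|u_j|\le C$.

In the bundle of section~\ref{sec:slicedefs}, the vector $v_0$ is tangent to a
fibre, while $u_0$ projects to a fixed non-zero vector in the base. The holonomy
map is a local biholomorphism on a neighborhood of the compact set $F(B)$. Hence
$|\det(u_0,v_0)|\ge c$, and in particular $|u_0|\ge c$.

Fix a basis contained in ${\cal C}$. One of its vectors $b$ satisfies
$|\det(u_0,b)|\ge c$. Then $v_0=\alpha u_0+\beta b$ with $|\alpha|\le C$ and
$|\beta|\ge c$, and so
$$|v_n|\ge c/R(w)-C .$$
This is the required bound when $R(w)$ is small. Otherwise we use the fact that
$|\det|$ is preserved, which gives
$|v_n|\ge|v_0|/\|M_n\cdots M_1\|\ge cR(w)$.
\end{proof}

Differentiating (\ref{eq:shift}) in $\tau$, we deduce that on the interior of $B$,
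\begin{equation}\label{eq:derivative}
|(F\circ g_w)'(\tau)|\asymp R(w)\,|\partial_\tau P(g_{w^*}\sigma,\tau)| .
\end{equation}

Choose a small closed disk $K$ in the interior of $B$ which is disjoint from all its
other images under $PGL(2,\ZZ)$. Let $\tau_*$ be its centre.

\begin{prop}\label{prop:size}
\begin{enumerate}
\item $|(F\circ g_w)'(\tau_*)|\asymp R(w)$. The sets $F(g_wK)$ are pairwise disjoint,
and $F(g_wK)$ contains the disk of radius $cR(w)$ about $F(g_w\tau_*)$.
\item Each irrational $\nu\in(0,1)$ is the end of a path $\gamma$ from $\tau_*$, in the
interior of $B$, such that $F\circ g_w\circ\gamma$ has length at most $CR(w)$ for
every $w$. In particular, $F(I_w)$ lies within $CR(w)$ of $F(g_w\tau_*)$.
\end{enumerate}
\end{prop}

\begin{proof}
The maximum over $K$ of $|\partial_\tau P(\sigma',\cdot)|$ is a continuous function of
$\sigma'\in B$. It is positive because $P$ is injective, so it is comparable to $1$.
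By (\ref{eq:derivative}), the maximum of $|(F\circ g_w)'|$ over $K$ is comparable
to $R(w)$. The map $F\circ g_w$ or its conjugate is univalent on $\HH$. Part 1 now
follows from Koebe's distortion and one-quarter theorems.

Let $\beta_a$ be the path from $\tau_*$ to $g_a\tau_*$ which runs straight to
$g_1\tau_*$ and then follows $g_1(\tau_*+t)$, $0\le t\le a-1$. It lies in the interior
of $B$. Its later part consists of the images under $g_1,\ldots,g_{a-1}$ of the
fixed segment $[\tau_*,\tau_*+1]$. By Koebe's theorem, part 1 and (\ref{eq:R}), the
length of $F\circ g_w\circ\beta_a$ is at most
$$C\Bigl(R(w)+\sum_{b\ge1}R(wb)\Bigr)\le CR(w).$$
If $\nu=[0;a_1,a_2,\ldots]$, let $\gamma$ be the concatenation of the paths
$g_{a_1\ldots a_j}\circ\beta_{a_{j+1}}$, $j\ge0$. The length of
$F\circ g_w\circ\gamma$ is at most $C\sum_jR(wa_1\ldots a_j)\le CR(w)$. The last
statement follows by continuity of $F$.
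\end{proof}

\section{Hausdorff dimension}\label{sec:dimension}

\subsection{The exponent $d$}

For $s>1/3$, let $Z_n(s)=\sum_{|w|=n}R(w)^s$. By (\ref{eq:R}), this sum is finite and
$Z_{n+k}(s)\asymp Z_n(s)Z_k(s)$. Hence there is a number $\pr(s)$ with
$$Z_n(s)\asymp e^{n\pr(s)} .$$
The function $\pr$ is convex, by H\"older's inequality, and so is continuous. It is
strictly decreasing because $R(w)\le C\theta^{|w|}$.

\begin{prop}\label{prop:pressure}
$\pr(1)>0>\pr(2)$.
\end{prop}

\begin{proof}
We use the Maskit slice. The disjoint sets $F(g_wK)$ lie in the bounded set $F(B)$
and have area at least $cR(w)^2$. So $\sum_nZ_n(2)<\infty$, and $\pr(2)<0$.

Suppose that $\pr(1)\le0$, so that $Z_n(1)$ is bounded. The sets $F(I_w)$ with
$|w|=n$ cover all but countably many points of the arc $F([0,1])$, and have
diameter at most $CR(w)$. So this arc has finite length. Since $F(B)$ has finite
area, almost every vertical segment in $B$ has an image of finite length. Two such
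segments cut out a rectangle whose image is bounded by a rectifiable Jordan curve.
By the theorem of F. and M. Riesz (\cite{Pommerenke}, section 6.3), $F'$ has a
finite non-zero nontangential limit at almost every point $\nu$ of the base of this
rectangle.

Let $\nu=[0;a_1,a_2,\ldots]$ be such a point, and let
$\tau_n=g_{a_1\ldots a_n}\tau_*$. By (\ref{eq:gauss}), $\tau_n$ tends to $\nu$
nontangentially. Hence $F'(\tau_{n+1})/F'(\tau_n)\to1$. But by
proposition~\ref{prop:size}, (\ref{eq:gauss}) and (\ref{eq:R}),
$$\frac{|F'(\tau_{n+1})|}{|F'(\tau_n)|}\asymp
\frac{a_{n+1}^{-3}}{a_{n+1}^{-2}}=\frac1{a_{n+1}} .$$
So the partial quotients of $\nu$ are bounded. This is impossible, because the
numbers with bounded partial quotients have measure zero.
\end{proof}

We define $d\in(1,2)$ by $\pr(d)=0$. Then $\sum_wR(w)^s$ converges if and only if
$s>d$. Notice that the numbers $R(w)$, and so $d$, were defined without reference
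to a slice.

\subsection{Boundaries of slices}

\begin{proof}[Proof of theorem~\ref{thm:dim}]
By lemma~\ref{lem:standard} and the remarks after it, it is enough to show that
$F(I_{w_0})$ has dimension $d$ for every standard slice and every word $w_0$.

The covers by the sets $F(I_w)$, $|w|=n$, together with the bound $Z_n(d)\le C$,
show that the dimension is at most $d$.

For the lower bound, let $1<s<d$. Choose $C_0\ge1$ with
$R(ww')\ge R(w)R(w')/C_0$ for all $w,w'$. Since $Z_n(s)\to\infty$, there is a finite
set ${\cal W}$ of words, all of the same positive length, with
$\sum_{\cal W}R(w)^s\ge C_0^s$. Choose $w_1,w_2,\ldots$ independently from ${\cal W}$,
with probabilities proportional to $R(w)^s$. Let $\omega$ be the distribution of the
number with continued fraction $w_0w_1w_2\cdots$. Then
$$\omega(I_{w_0\ldots w_k})\le\prod_{i=1}^k\bigl(R(w_i)/C_0\bigr)^s
\le CR(w_0\ldots w_k)^s .$$

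Let $\rho>0$ be small, and stop each sequence at the first $k$ for which
$R(w_0\ldots w_k)\le\rho$. Since ${\cal W}$ is finite, each stopped word $w$ has
$R(w)\asymp\rho$. Suppose that $F(I_w)$ meets a given disk of radius $\rho$. By
proposition~\ref{prop:size}, $F(g_wK)$ then contains a disk of radius $c\rho$ within
distance $C\rho$ of the given one. These disks are disjoint, so there is a bounded
number of such words. Thus $F_*\omega$ gives mass at most $C\rho^s$ to each disk of
radius $\rho$. By the mass distribution principle, the dimension is at least $s$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:series}]
Let $r=g_w(0)$ and consider the chain of type $w$ with parameters $\sigma=\tau=0$.
It starts at $\Psi(\mu_r)$, and the solution with $v_0=\Psi'(\mu_r)$ is expanding. So
$|v_n|\asymp1/R(w)$ and $h(v_n)\ge0$.

The last point of the chain is $P(g_{w^*}0,0)$. By lemma~\ref{lem:parabolic} and
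compactness, $v_n$ makes a definite angle with $E^-$, which is the kernel of the
differential of $\phi\mapsto\phi(0)$. The value of $T_w\Psi(\mu)$ at the slope $0$ is
$t_r(\mu)$ or its conjugate. Therefore
$$D(w)=|t_r'(\mu_r)|\asymp|v_n|\asymp1/R(w).$$
The theorem follows from (\ref{eq:R}), since each rational in $[0,1]$ equals
$g_w(0)$ for one or two words.
\end{proof}

\subsection{The boundary of quasifuchsian space}

\begin{lemma}\label{lem:osc}
The set $P(\sigma,I_w)$ has diameter at most $CR(w)$, uniformly for $\sigma\in[0,1]$,
and uniformly for $\sigma$ in any compact subset of the interior of $B$.
\end{lemma}

\begin{proof}
In the second case this follows from proposition~\ref{prop:size}, because $\Psi$ is
locally Lipschitz. In the first case we may assume by continuity that
$\sigma=g_{u^*}(0)$ for some word $u$. Let $\gamma$ be a path as in
proposition~\ref{prop:size}. Apply (\ref{eq:derivative}) to the Maskit slice and the
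word $u$. It shows that the length of $P(\sigma,g_w\gamma)$ is comparable to that of
$F\circ g_{uw}\circ\gamma$ divided by $R(u)$. This is at most
$CR(uw)/R(u)\le CR(w)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:QF}]
By theorem~\ref{thm:minsky}, $\partial\QF$ consists of the groups with at least one
end invariant in $\hat\RR$. Near these groups the map from $V$ to the character
variety is a local biholomorphism, so we may work in $V$.

In the bundle of section~\ref{sec:slicedefs}, the union of the boundaries of the
Bers slices meets every fibre in a set of dimension $d$. By Eilenberg's inequality
(\cite{Mattila}, theorem 7.7), this union has dimension at least $2+d$. The same is
true of its image under the holonomy map. This proves the lower bound.

For the upper bound, the groups with a rational end invariant lie on countably many
complex curves and can be ignored. By lemma~\ref{lem:standard} and
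(\ref{eq:symm}), the others are covered by countably many smooth images of sets of
two kinds. These are $P(U\times[0,1])$, where $U$ is a closed disk in the interior
of $B$, and $P([0,1]\times[0,1])$. Let $s>d$.

By Cauchy's estimate, $P$ is uniformly Lipschitz in $\sigma\in U$. With
lemma~\ref{lem:osc}, this shows that $P(U\times I_w)$ can be covered by $CR(w)^{-2}$
balls of radius $R(w)$. Since $Z_n(s)\to0$, sets of the first kind have dimension
at most $2+s$.

For the second kind, let $0<\rho<1$ and call $w$ {\em large} if $R(w)>\rho$. Every
irrational in $[0,1]$ lies in some $I_{wa}$ for which $w$ is large and $wa$ is not.
Fix a large $w$, and let $A$ be the least integer with $A^3\ge R(w)/\rho$. For $a>A$
we have $R(wa)\le C\rho$, and $\sum_{a>A}R(wa)\le CA\rho$. So the adjacent intervals
$I_{wa}$, $a>A$, can be grouped into at most $CA$ intervals, on each of which every
$P(\sigma,\cdot)$, $\sigma\in[0,1]$, varies by at most $C\rho$. There are at most $A$
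other intervals $I_{wa}$ with $wa$ not large, and they have the same property. The
total number of intervals is at most
$$C\sum_{w\ {\rm large}}(R(w)/\rho)^{1/3}\le C\rho^{-s}\sum_wR(w)^s\le C\rho^{-s}.$$

By (\ref{eq:symm}), exchanging the two arguments of $P$ amounts to applying a fixed
diffeomorphism of $V$. So the same intervals serve in the first variable. Thus
$P([0,1]\times[0,1])$ is covered by $C\rho^{-2s}$ sets of diameter $C\rho$. Its
dimension is therefore at most $2d$, which is less than $2+d$.
\end{proof}

\section{Self-similarity}\label{sec:selfsim}

\begin{proof}[Proof of theorem~\ref{thm:selfsim}]
By lemma~\ref{lem:standard}, or by a translation in the Maskit case, we may assume
that the slice is standard and that $\nu\in(0,1)$. The continued fraction of $\nu$ is
eventually periodic, so $g=g_ug_wg_u^{-1}$ for words $u,w$ of even length. Replace
$F,\Psi,\sigma,g,\nu$ by $F\circ g_u$, $T_u\circ\Psi$, $g_{u^*}\sigma$, $g_w$,
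$g_u^{-1}\nu$. The estimates of section~\ref{sec:slices} still hold, with constants
depending on $u$.

The map $T=T_w$ is holomorphic. It fixes $\phi_*=P(\sigma_*,\nu)$, where $\sigma_*$ is
the fixed point of $g_{w^*}$ in $[0,1]$. Its derivative $L$ at $\phi_*$ has
determinant one, and $\|L^n\|\asymp1/R(w^n)$ grows exponentially. So $L$ has
eigenvalues $m^{\pm1}$ with $|m|>1$, and $R(w^n)\asymp|m|^{-n}$. Put
$$t_0=F(\nu),\qquad\psi_n(z)=T^n\Psi(t_0+z/m^n).$$

We claim that $\psi_n$ converges locally uniformly on $\CC$ to an injective map.
By lemma~\ref{lem:close}, $\psi_n(0)\to\phi_*$ exponentially fast. The vector
$\psi_n'(0)$ is obtained from $\Psi'(t_0)$ by applying $n$ matrices which differ from
$L/m$ by summable errors. The powers of $L/m$ converge to the projection onto the
expanding eigenline. So $\psi_n'(0)$ converges to a vector $b$ in this line, and
$b\ne0$ by proposition~\ref{prop:tangent}.

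In a norm for which $\|L\|=|m|$, we have
$\|DT(\phi)\|\le|m|(1+C|\phi-\phi_*|)$ near $\phi_*$. For small $|z|$, induction on
$j\le n$ then shows that $T^j\Psi(t_0+z/m^n)$ is within $C|z||m|^{j-n}$ of
$T^j\Psi(t_0)$, the error factors having a bounded product. So the $\psi_n$ are
uniformly bounded near $0$. Now $\psi_n(z)=T^k\psi_{n-k}(z/m^k)$. For fixed $k$, as
$n\to\infty$,
$$\psi_{n-k}(z/m^k)=\phi_*+zb/m^k+O(|m|^{-2k})+o(1).$$
By the same estimate on $DT$, the map $T^k$ magnifies this error by at most
$C|m|^k$. Hence $\psi_n$ converges uniformly near $0$ to
$$\psi(z)=\lim_{k\to\infty}T^k(\phi_*+zb/m^k).$$
The relation $\psi_n(mz)=T\psi_{n-1}(z)$ extends the convergence to $\CC$ and gives
$\psi(mz)=T\psi(z)$. Since $\psi'(0)\ne0$ and $T$ is injective, $\psi$ is injective.
This proves the claim. The map $\psi$ is the Poincar\'e parametrization of the
unstable manifold of $\phi_*$, which is unique up to rescaling $z$.

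Let $F_n(x)=m^n(F(g^nx)-t_0)$. By proposition~\ref{prop:size}, these functions are
uniformly bounded on $[0,1]$. By (\ref{eq:shift}),
$$\psi_n(F_n(x))=P(g_{w^*}^n\sigma,x)\longrightarrow P(\sigma_*,x)=Q(\nu',x),$$
uniformly in $x\in[0,1]$. So $F_n$ converges uniformly on $[0,1]$ to
$\Phi=\psi^{-1}\circ Q(\nu',\cdot)$. This curve is injective, and it depends on the
slice only through the scale of $\psi$. Finally, the identity
$F_{n+1}=mF_n\circ g$ gives $\Phi\circ g=\Phi/m$, and extends the convergence to
compact subsets of $\hat\RR-\{\nu'\}$.
\end{proof}

\subsection{Examples}

\noindent{\em Example 1.} In the Maskit slice, $t_0(\mu)=-i\mu$ and
$t_{1/2}(\mu)=-(\mu^2-2\mu+2)$. The corresponding cusps are $2i$ and $1+i\sqrt3$, at
which the derivatives have modulus $1$ and $2\sqrt3$. For the slope $1/a$, take
$y=y'=2$ in equation~(\ref{eq:G}) below. This gives
$$\mu_{1/a}=2i\cos(\pi/a)+4\pi^2a^{-3}+o(a^{-3}),\qquad D(a)\sim a^3/\pi^2 .$$

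\medskip
\noindent{\em Example 2.} The map $T_1$ fixes the Markov map with
$\phi(0)=(3-i\sqrt3)/2$ and $\phi(\infty)=\phi(1)=(3+i\sqrt3)/2$. This is the fibre
group of the figure eight knot complement. Here $p_1=e^{i\pi/3}$, and the proof of
lemma~\ref{lem:flux} shows that the derivative of $T_{11}$ is
$$\begin{pmatrix}1&-i\sqrt3\\ i\sqrt3&4\end{pmatrix}.$$
So at the golden mean, the boundary of every Bers slice and of the Maskit slice is
asymptotically self-similar with ratio $m=(5+\sqrt{21})/2$. The corresponding ratio
on the real axis is $(7+3\sqrt5)/2$.

\section{Appendix}

\subsection{Proof of lemma~\ref{lem:flat}}\label{app:flat}

First, two consecutive edges cannot both be flat. If they were, the squares of the
ratios of the three traces on their common triangle would be real. By
(\ref{eq:markov}), the squares of the traces would then be real too. So $\bar\phi$
would differ from $\phi$ only by a change of lift. By (\ref{eq:symm}), the end
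invariants $(\sigma,\nu)$ and $(\nu,\sigma)$ would give the same group, contrary to
theorem~\ref{thm:minsky}.

Let $z_-,z,z_+$ be the values of $z_e$ on three consecutive edges. They are non-zero
and lie in the closed upper half plane, and $z\ne-1$. If the three edges have a
common end, the last equation in (\ref{eq:markov}) gives
\begin{equation}\label{eq:fan}
z_-z_+=(1+z)^2\qquad\mbox{or}\qquad(z_-z_+)^{-1}=(1+z^{-1})^2 .
\end{equation}
Otherwise it gives
\begin{equation}\label{eq:hinge}
(z_+/z_-)^{\pm1}=(1+z)^2/z .
\end{equation}

Suppose that $z$ is real. In case (\ref{eq:fan}), $z_-z_+$ is positive. In case
(\ref{eq:hinge}) with $z<0$, the quotient $z_+/z_-$ is negative. Either conclusion
forces $z_\pm$ to be real, which we have excluded. So at a flat edge with two
neighbours, $z>0$ and (\ref{eq:hinge}) holds.

If the lemma fails, flat and non-flat edges alternate. We can then find seven
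consecutive edges of which the second, fourth and sixth are flat, and these three
have positive values. The third edge is not flat and lies between two positive
values, so it cannot satisfy (\ref{eq:fan}). By (\ref{eq:hinge}), its value $z$ has
$z+1/z$ real, and hence $|z|=1$. The same holds for the fifth edge. At the fourth
edge, the left side of (\ref{eq:hinge}) therefore has modulus $1$, while the right
side is at least $4$. This is a contradiction. \qed

\subsection{Proof of lemma~\ref{lem:fans}}\label{app:fans}

For bounded $a$, parts 1 and 2 follow from compactness, since $T_a$ is a
diffeomorphism. So let $a$ be large. Write
$$x=\phi(0),\qquad y=\phi(\infty),\qquad y'=\phi(1/a),\qquad u=\phi(1)-xy/2 .$$
By (\ref{eq:markov}), $u^2=(x^2/4-1)y^2-x^2$.

As $a\to\infty$, the point $\phi$ tends uniformly to the compact set
$P(B\times\{0\})$, on which $x=2$ and $u=2i$. Near this set, $u$ is a holomorphic
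function of $(x,y)$, and $(x,y)$ are coordinates on $V$. In the same way,
$(\phi'(\infty),\phi'(0))=(\bar x,\overline{y'})$ are coordinates near
$P(\{0\}\times B)$. These changes of coordinates do not depend on $a$. It is therefore
enough to study the map $(x,y)\mapsto(x,y')$.

Put $x=2\cosh\Lambda$. Solving the linear recurrence in (\ref{eq:markov}) gives
$$y'=y\cosh a\Lambda+u\,\frac{\sinh a\Lambda}{\sinh\Lambda} .$$
This is a form of the bending formula of Parker and Series \cite{PS} which is used
in \cite{KS2}. The change of marking $\tau\mapsto-1/\tau$ moves the slope $0$ to
$\infty$, and moves the end invariants of $\phi$ to $\sigma$ and $-a-\bar\tau$. By
part 2 of theorem~\ref{thm:minsky}, the complex length of this curve satisfies
$2\pi i/\lambda=-a+O(1)$. So we may take
$$\Lambda=i\pi/a+\zeta/a^2$$
with $\zeta$ bounded. The values $y$ and $y'$ are also bounded. Substituting, we find
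$$x=2\cos(\pi/a)+a^{-3}\bigl(2\pi i\zeta+O(1/a)\bigr),\qquad
y'=-y-2\zeta/\pi+O(1/a).$$
The error terms are holomorphic in $(y,\zeta)$ and uniform on bounded sets. For large
$a$, the second equation thus determines $\zeta$ as a holomorphic function of
$(y,y')$ on any fixed ball. Hence all steps of type $a$ lie on the surface
\begin{equation}\label{eq:G}
x=2\cos(\pi/a)+a^{-3}G_a(y,y'),\qquad G_a\to-i\pi^2(y+y'),
\end{equation}
where the convergence is uniform, with all derivatives, on a fixed large ball.

The surfaces (\ref{eq:G}) have uniformly bounded second derivatives, which gives the
estimate $C\kappa^2$ in part 2. Their tangent planes converge to the plane
$\dot x=0$, which gives part 3. Differentiating (\ref{eq:G}) gives
$$\dot y'=\frac{a^3\dot x-(\partial_yG_a)\,\dot y}{\partial_{y'}G_a} .$$
So $a^{-3}M$ is bounded, and is a uniformly Lipschitz function of the pair
$(\phi,\phi')$. This proves the upper bound in part 1 and the rest of part 2.

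Finally, lemma~\ref{lem:parabolic} and compactness show that for large $a$, the
condition $h(v)\ge0$ implies $|\dot x|\ge c|v|$. Then $|\dot y'|\ge ca^3|v|$, which
completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ASWY} H. Akiyoshi, M. Sakuma, M. Wada and Y. Yamashita, {\em Punctured torus
groups and 2-bridge knot groups I}, Lecture Notes in Math. 1909, Springer, 2007.

\bibitem{Bowditch} B. Bowditch, Markoff triples and quasifuchsian groups, {\em Proc.
London Math. Soc.} 77 (1998), 697--736.

\bibitem{BQ} Bowditch's conjecture for the once-punctured torus, preprint,
arXiv:2612.26701.

\bibitem{Bowen} R. Bowen, Hausdorff dimension of quasi-circles, {\em Publ. Math.
IH\'ES} 50 (1979), 11--25.

\bibitem{Cantat} S. Cantat, Bers and H\'enon, Painlev\'e and Schr\"odinger, {\em Duke
Math. J.} 149 (2009), 411--460.

\bibitem{Choi} Y.-E. Choi, Positively oriented ideal triangulations on hyperbolic
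three-manifolds, {\em Topology} 43 (2004), 1345--1371.

\bibitem{Goodman} D. Goodman, Spirals in the boundary of slices of quasi-Fuchsian
space, {\em Conform. Geom. Dyn.} 10 (2006), 136--158.

\bibitem{Gueritaud} F. Gu\'eritaud, with an appendix by D. Futer, On canonical
triangulations of once-punctured torus bundles and two-bridge link complements,
{\em Geom. Topol.} 10 (2006), 1239--1284.

\bibitem{Kapovich} M. Kapovich, On the dynamics of pseudo-Anosov homeomorphisms on
representation varieties of surface groups, {\em Ann. Acad. Sci. Fenn. Math.} 23
(1998), 83--100.

\bibitem{KS1} L. Keen and C. Series, Pleating coordinates for the Maskit embedding of
the Teichm\"uller space of punctured tori, {\em Topology} 32 (1993), 719--749.

\bibitem{KS2} L. Keen and C. Series, Pleating invariants for punctured torus groups,
{\em Topology} 43 (2004), 447--491.

\bibitem{KSWY} Y. Komori, T. Sugawa, M. Wada and Y. Yamashita, Drawing Bers embeddings
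of the Teichm\"uller space of once-punctured tori, {\em Experiment. Math.} 15 (2006),
51--60.

\bibitem{Lackenby} M. Lackenby, The canonical decomposition of once-punctured torus
bundles, {\em Comment. Math. Helv.} 78 (2003), 363--384.

\bibitem{Luo} F. Luo, Monodromy groups of projective structures on punctured surfaces,
{\em Invent. Math.} 111 (1993), 541--555.

\bibitem{Mattila} P. Mattila, {\em Geometry of sets and measures in Euclidean spaces},
Cambridge University Press, 1995.

\bibitem{McM} C. McMullen, {\em Renormalization and 3-manifolds which fiber over the
circle}, Ann. of Math. Studies 142, Princeton University Press, 1996.

\bibitem{Minsky} Y. Minsky, The classification of punctured-torus groups, {\em Ann. of
Math.} 149 (1999), 559--626.

\bibitem{Miyachi} H. Miyachi, Cusps in complex boundaries of one-dimensional
Teichm\"uller space, {\em Conform. Geom. Dyn.} 7 (2003), 103--151.

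\bibitem{NZ} W. Neumann and D. Zagier, Volumes of hyperbolic three-manifolds,
{\em Topology} 24 (1985), 307--332.

\bibitem{PS} J. Parker and C. Series, Bending formulae for convex hull boundaries,
{\em J. Anal. Math.} 67 (1995), 165--198.

\bibitem{Pommerenke} Ch. Pommerenke, {\em Boundary behaviour of conformal maps},
Springer, 1992.

\bibitem{Shishikura} M. Shishikura, The Hausdorff dimension of the boundary of the
Mandelbrot set and Julia sets, {\em Ann. of Math.} 147 (1998), 225--267.

\bibitem{Woj} M. Wojtkowski, Invariant families of cones and Lyapunov exponents,
{\em Ergodic Theory Dynam. Systems} 5 (1985), 145--161.

\bibitem{Wright} D. Wright, Searching for the cusp, in {\em Spaces of Kleinian groups},
London Math. Soc. Lecture Note Ser. 329, Cambridge University Press, 2006, 301--336.

\end{thebibliography}

\end{document}
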